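# Ample cotangent bundles without negative curvature, and the non-algebraicity of Griffiths positivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Griffiths' conjecture fails for cotangent bundles. In every dimension $n\ge2$ there are smooth complete intersections with ample cotangent bundle and no Hermitian metric of nonpositive bisectional curvature, even a singular one. Others have ample cotangent bundle and no Kähler metric of nonpositive holomorphic sectional curvature. For $n\ge 3$ the latter can happen even when a Hermitian metric of negative bisectional curvature exists. Finally, neither negative curvature nor Griffiths positivity is invariant under Galois conjugation. Hence no algebraic condition can replace ampleness in Griffiths' conjecture.

## 1. Introduction

### 1.1. What was known

Griffiths [Gr] conjectured that a vector bundle $E$ on a projective manifold is ample if and only if it has a Griffiths positive Hermitian metric. This holds for line bundles by Kodaira's theorem, and on curves [U]. The main general evidence came from the curvature of direct images. Berndtsson [B] proved that $E\otimes\det E$ is Nakano positive when $E$ is ample, and Liu and Yang [LY] developed such curvature formulas for direct images of vector bundles.

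The conjecture was disproved in 2026 by Du and Xie [DX1] on an abelian surface, and in [O] on $\mathbb P^1\times\mathbb P^1$. Liu and Wan [LW] gave stronger counterexamples on Hirzebruch surfaces. These results leave two basic questions.

**Question I.** Is Griffiths positivity equivalent to some other algebro-geometric condition?

**Question II.** Does the conjecture hold for cotangent bundles? More precisely, consider three conditions on a projective manifold $X$:

1. $X$ has a Kähler metric of negative holomorphic bisectional curvature.
2. $X$ has a Hermitian metric of negative holomorphic bisectional curvature; equivalently, $\Omega_X$ is Griffiths positive.
3. $\Omega_X$ is ample.

We have (1) ⇒ (2) ⇒ (3). Can either implication be reversed?

For positive curvature and the tangent bundle, the three conditions are equivalent by Mori's theorem [M]. In the negative case the following was known.

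- Condition (3) is equivalent to the existence of a negatively curved *Finsler* metric (Kobayashi [K]).
- A general complete intersection of dimension $n$, codimension $c\ge n$ and sufficiently large degrees satisfies (3) (Xie [X]; see also Brotbek–Darondeau [BD]).
- For $c\ge 3n-1$ and large equal degrees, *some* complete intersections satisfy (1) (Mohsen [Mo]).
- Some Kobayashi hyperbolic surfaces have no Hermitian metric of negative holomorphic sectional curvature (Demailly [De]; see also [BG]). Demailly's obstruction is a very singular curve, which also prevents $\Omega_X$ from being ample.

Du and Xie close [DX1] by raising the question of Griffiths positivity for the cotangent bundles of general complete intersections.

### 1.2. Results

We answer Questions I and II in the negative.

Put $N=n+c$. Let $S=S(n;d_1,\dots,d_c)$ be the Zariski open set of tuples $F$ of forms of degrees $d_1,\dots,d_c$ that cut out transversally a smooth $n$-fold $X_F\subset\mathbb P^N$. The word "open" without qualification refers to the Euclidean topology.

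A **psh form** on $X$ is a plurisubharmonic function $h:T_X\to[0,\infty)$ on the total space of the tangent bundle whose restriction to each fibre is a positive semidefinite Hermitian form. A Hermitian metric is a psh form exactly when its bisectional curvature is nonpositive. In general, psh forms may be discontinuous and everywhere degenerate.

**Theorem 1.** *Let $n\ge2$ and $c,d\ge1$. The set of $F\in S(n;d,\dots,d)$ such that $X_F$ carries no nonzero psh form is nonempty and open.*

*Consequently, for $c\ge n$ and all large $d$, there are smooth complete intersections defined over $\mathbb Q$ whose cotangent bundle is ample but not Griffiths semipositive.*

Thus Griffiths positivity of $\Omega_X$ fails to hold for a Zariski general, or very general, member of these families. For the examples in Theorem 1, no Griffiths semipositive bundle even has a nonzero morphism to $\Omega_X$, since dualizing would give a nonzero psh form. This applies to all the direct images of [B], although $\Omega_X\otimes K_X$ is one of them.

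**Theorem 2.** *For every $n\ge2$ and every multidegree, there is a nonempty open set of $F\in S$ such that $X_F$ has no Kähler metric of nonpositive holomorphic sectional curvature. If $n\ge3$, this set can be taken to contain every $F$ for which $X_F$ contains a rational curve.*

*Consequently, in every dimension $n\ge 2$ there are manifolds with ample cotangent bundle and no such metric.*

**Theorem 3.** *For every $n\ge3$ there is a smooth $n$-dimensional complete intersection that has a Hermitian metric of negative bisectional curvature, but no Kähler metric of nonpositive holomorphic sectional curvature.*

**Theorem 4.** *For every $n\ge2$ there is a smooth $n$-dimensional complete intersection over the cyclotomic field $\mathbb Q(\zeta_7)$, with ample cotangent bundle, that has three Galois conjugates $X_1,X_2,X_3$ with the following properties:*

- *$X_1$ has a Kähler metric of negative bisectional curvature;*
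- *$X_2$ has no nonzero psh form, hence no Hermitian metric of nonpositive bisectional curvature;*
- *$X_3$ has no Kähler metric of nonpositive holomorphic sectional curvature.*

For $\sigma\in\operatorname{Aut}(\mathbb C)$, let $(X^\sigma,E^\sigma)$ be the pair obtained by applying $\sigma$ to the equations of $(X,E)$.

**Corollary 5.** *(a) Griffiths positivity of rank $r$ bundles on projective $n$-folds is invariant under $\operatorname{Aut}(\mathbb C)$ if and only if $r=1$ or $n=1$.*

*(b) There is a dual Nakano positive bundle of rank two on a surface that has a conjugate which is not Griffiths semipositive.*

Ampleness, stability, Chern number inequalities, vanishing of coherent cohomology and global generation on finite covers are all invariant under $\operatorname{Aut}(\mathbb C)$. So no condition built from such notions characterizes Griffiths positivity or dual Nakano positivity. This is consistent with the criterion of [DX2], which uses complex conjugation.

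### 1.3. Method and scope

Combining an open analytic obstruction with the Zariski openness of ampleness is the strategy of [DX1]. The obstructions here are different. They come from a compactness argument in which the manifold itself varies (§2). We apply it to a quotient of a product of curves (§3) and to rational curves (§4). In §5 we prove a quantitative form of Mohsen's theorem, using the peak sections of Donaldson's method [Do] and the Lovász local lemma.

We do not decide whether ampleness of $\Omega_X$ gives a *Hermitian* metric of negative holomorphic *sectional* curvature. Theorem 1 for unequal degrees and Theorem 3 for surfaces are also left open.

## 2. Compactness

All curvatures are those of the Chern connection. We write $h(v)=h(v,v)$, with $h(\cdot,\cdot)$ linear in the first variable, and $\omega_h$ for the associated $(1,1)$-form. The Fubini–Study metric is $g_{FS}$, and $\omega_{FS}$ represents the hyperplane class $H$.

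For a complex submanifold $X$ of a Hermitian manifold $V$, the Gauss equation reads
$$R^X(w,\bar w,v,\bar v)=R^V(w,\bar w,v,\bar v)-|\mathrm{II}(w,v)|^2,\tag{2.1}$$
where $\mathrm{II}(w,v)$ is the normal component of $\nabla_wv$.

Call $h$ **admissible** if it is either a psh form or a Hermitian metric of nonpositive holomorphic sectional curvature. In both cases, *$h(f')$ is subharmonic for every holomorphic disc $f$*. This is clear in the first case. In the second, (2.1) shows that $\log h(f')$ is subharmonic where $f'\neq0$, and the sub-mean inequality is trivial at the zeros of $f'$.

Let $B_r$ denote the Euclidean ball of radius $r$.

**Lemma 2.1.** *If $h$ is admissible on $B_4\subset\mathbb C^n$, then*
$$h_x(v)\le C_n|v|^2\int_{B_3}\operatorname{tr}h\qquad(x\in B_1).$$

*Proof.* Let $|v|=1$. For $a\in B_1$ put $f_a(\zeta)=x+\zeta v+\zeta^2a$. On the closed unit disc, $|f_a|<3$ and $|f_a'|\le3$. Therefore
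$$h_x(v)\le\frac9{2\pi}\int_0^{2\pi}\operatorname{tr}h\big(f_a(e^{i\theta})\big)\,d\theta .$$
Average over $a$. For fixed $\theta$, the point $f_a(e^{i\theta})$ is uniformly distributed in a unit ball contained in $B_3$. ∎

The universal family $\mathcal X\to S$ is a proper holomorphic submersion. Let $F_j\to F_0$ in $S$, and write $X_j=X_{F_j}$. Choose finitely many holomorphic product charts $B_4\times S'$ of $\mathcal X$, over a neighbourhood $S'$ of $F_0$, such that the sets $B_1\times S'$ cover $X_0$. They then cover $X_j$ for large $j$. Lemma 2.1 shows that, for admissible $h_j$ on $X_j$,
$$\int_{X_j}\omega_{h_j}\wedge\omega_{FS}^{n-1}=1\quad\Longrightarrow\quad h_j\le C\,g_{FS},\tag{2.2}$$
with $C$ independent of $j$. The lemma also shows that a psh form vanishing almost everywhere is zero. Hence every nonzero psh form can be normalized as in (2.2).

**Proposition 2.2.** *The set of $F\in S$ such that $X_F$ carries a nonzero psh form is closed.*

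*Proof.* Let $F_j\to F_0$, and let $h_j$ be normalized psh forms on $X_j$. By (2.2), after passing to a subsequence, the coefficient matrices of $h_j$ in each chart converge weak-$*$ in $L^\infty_{\rm loc}$ to a semipositive matrix function $A(z)$.

The function $(z,v)\mapsto A(z)(v)$ is a distributional limit of plurisubharmonic functions. So it agrees almost everywhere with a unique plurisubharmonic function $h$. Let $\rho_\varepsilon$ be a radial mollifier on $\mathbb C^n$. The convolutions of $h$ with $\rho_\varepsilon(z)\rho_\varepsilon(v)$ converge to $h$ at every point, and they equal
$$(A*\rho_\varepsilon)(z)(v)+O(\varepsilon^2).$$
Hence $h(z,\cdot)$ is a semipositive Hermitian form for every $z$.

The transition maps of $X_j$ converge smoothly to those of $X_0$. The local limits therefore agree almost everywhere on overlaps, and hence everywhere, being plurisubharmonic. They define a psh form on $X_0$. Using a partition of unity, the normalization passes to the weak-$*$ limit. So this form is nonzero. ∎

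## 3. Proof of Theorem 1

Fix distinct rational numbers $a_0,\dots,a_N$. For $1\le m<N$ let
$$Y_m=\{[x]\in\mathbb P^N:\ x_j^d=p(a_j)\text{ for all }j,\text{ for some polynomial }p\text{ of degree}\le m\}.$$
Put $b_j=\prod_{l\ne j}(a_j-a_l)^{-1}$. By Lagrange interpolation, $\sum_j b_jq(a_j)=0$ whenever $\deg q<N$. A dimension count then shows that $Y_m$ is defined by
$$\sum_{j=0}^N b_ja_j^ix_j^d=0,\qquad 0\le i\le N-m-1 .$$

At a point of $Y_m$ the polynomial $p$ is nonzero, so at most $m$ coordinates vanish. The Jacobian matrix $(d\,b_ja_j^ix_j^{d-1})$ therefore has rank $N-m$, by Vandermonde's determinant. Thus $Y_m$ is a smooth complete intersection of dimension $m$, and in particular it is connected.

Write $Y=Y_n$ and $\Sigma=Y_1$. Let $G$ be the group of diagonal matrices whose diagonal entries are $d$-th roots of unity. It acts on $Y$ and on $\Sigma$. The fibres of the map $\Sigma\to\mathbb P^1$, $[x]\mapsto[p]$, are the $G$-orbits. Hence $\Sigma/G=\mathbb P^1$, and
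$$H^0(\Sigma,\Omega_\Sigma)^G=0.\tag{3.1}$$

Coordinatewise multiplication defines a morphism
$$\pi:\Sigma^n\to Y,$$
corresponding to multiplication of $n$ nonzero polynomials of degree at most one. It is symmetric in its arguments, and
$$\pi(g_1y_1,\dots,g_ny_n)=g_1\cdots g_n\,\pi(y_1,\dots,y_n).$$
It is surjective: factor $p$, extract $d$-th roots, and correct by an element of $G$. This description of $Y$ is classical; see Terasoma [T].

**Proposition 3.1.** *If $n\geq 2$, every psh form on $Y$ is zero.*

*Proof.* Let $h$ be a psh form. Replacing it by the larger form $\sum_{g\in G}g^*h$, we may assume it is $G$-invariant. Then $\tilde h=h\circ d\pi$ is a $G^n$-invariant psh form on $\Sigma^n$.

*Step 1: $\tilde h$ is a product form.* (For smooth Kähler metrics on products, compare Zheng [Z].)

Write $\Sigma^n=\Sigma\times Z$, and fix $y\in\Sigma$ and $v\in T_y\Sigma$. The function
$$u(z,w)=\tilde h_{(y,z)}(v+w)$$
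is plurisubharmonic on the total space of $T_Z$. On the zero section, which is compact and connected, it equals a constant $a$.

Put $\beta_z(w)=\tilde h_{(y,z)}(w,v)$. For $|\lambda|=1$ and $\varepsilon>0$, the function
$$\frac{u(z,\varepsilon\lambda w)-a}{2\varepsilon}=\operatorname{Re}\big(\lambda\beta_z(w)\big)+\frac\varepsilon2\,\tilde h_{(y,z)}(w)$$
is plurisubharmonic. It decreases to $\operatorname{Re}(\lambda\beta)$ as $\varepsilon\downarrow0$, so this limit is plurisubharmonic too.

Taking $\lambda=\pm1,\pm i$ shows that the real and imaginary parts of $\beta$ are pluriharmonic on $T_Z$. Write $\beta=\sum_k\beta_k(z)w_k$ in coordinates. Then
$$\frac{\partial\beta_k}{\partial\bar z_l}=\frac{\partial^2\beta}{\partial w_k\,\partial\bar z_l}=0 .$$
So $\beta$ is a holomorphic one-form on $Z=\Sigma^{n-1}$. It is $G^{n-1}$-invariant. By (3.1) it vanishes along every coordinate curve, and hence $\beta=0$.

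The same argument applies to each factor. Thus the factors are mutually orthogonal for $\tilde h$, and the norm on the $i$-th factor depends only on $y_i$:
$$\tilde h_{(y_1,\dots,y_n)}(v_1,\dots,v_n)=\sum_{i=1}^n q_i(y_i,v_i),\qquad q_i\ge0 .$$

*Step 2: every $q_i$ vanishes.* Let $y\in\Sigma$, $v\in T_y\Sigma$ and $i\ne j$. At the point $(y,\dots,y)$, consider the tangent vector with $v$ in position $i$, $-v$ in position $j$, and zero elsewhere. Since $\pi$ is symmetric, $d\pi$ kills this vector. Therefore
$$q_i(y,v)+q_j(y,v)=0,$$
and so $q_i=0$.

Hence $\tilde h=0$, and $h$ vanishes over the regular values of the surjective map $\pi$. So $h$ vanishes almost everywhere, and therefore everywhere. ∎

Propositions 2.2 and 3.1 prove the first assertion of Theorem 1.

The open set in question contains a rational point, namely the equations of $Y$. Its rational points are therefore Zariski dense in $S$. For $c\ge n$ and large $d$, the bundle $\Omega_{X_F}$ is ample for all $F$ in a nonempty Zariski open set [X]. This proves the second assertion. ∎

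## 4. Proof of Theorem 2

The next proposition shows that rational curves on one manifold can obstruct Kähler metrics on all nearby manifolds, including those that contain no rational curve.

**Proposition 4.1.** *Let $F_0\in S$. Suppose that the Poincaré dual of $H^{n-1}$ in $H_2(X_0,\mathbb R)$ is a linear combination of classes of rational curves. Then for all $F$ near $F_0$, the manifold $X_F$ has no Kähler metric of nonpositive holomorphic sectional curvature.*

*Proof.* Suppose that $F_j\to F_0$ and that each $X_j$ has such a metric $h_j$. Normalize as in (2.2), so that $h_j\le Cg_{FS}$.

Fix a distance on the total space of $T_{\mathcal X/S}$. For $\xi\in T_{X_0}$ define
$$\phi(\xi)=\lim_{\varepsilon\downarrow0}\ \limsup_{j\to\infty}\ \sup\{h_j(\xi'):\xi'\in T_{X_j},\ \operatorname{dist}(\xi',\xi)<\varepsilon\}.$$
This function is upper semicontinuous, and $0\le\phi\le Cg_{FS}$. If $\xi_j\in T_{X_j}$ tends to $\xi$ along a subsequence, then $\limsup h_j(\xi_j)\le\phi(\xi)$. For a suitable subsequence and suitable $\xi_j$, we have $h_j(\xi_j)\to\phi(\xi)$.

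*Step 1: $\phi(f')=0$ for every holomorphic map $f:\mathbb P^1\to X_0$.*

We first show that $\phi(f'(\zeta))$ is subharmonic on $\mathbb C$. After a translation, it suffices to check the sub-mean inequality on small circles about $0$.

Work in a product chart. Along a subsequence, choose $(x_j,v_j)\in T_{X_j}$ tending to $(f(0),f'(0))$ with $(h_j)_{x_j}(v_j)\to\phi(f'(0))$. The formula
$$f_j(\zeta)=f(\zeta)+(x_j-f(0))+\zeta\,(v_j-f'(0))$$
defines holomorphic discs in $X_j$ that converge to $f$ near $0$. The sub-mean inequality for $h_j(f_j')$, the uniform bound and Fatou's lemma give
$$\phi(f'(0))\le\frac1{2\pi}\int_0^{2\pi}\limsup_j h_j\big(f_j'(re^{i\theta})\big)\,d\theta\le\frac1{2\pi}\int_0^{2\pi}\phi\big(f'(re^{i\theta})\big)\,d\theta .$$

So $\phi(f')$ is subharmonic. It is nonnegative and tends to zero at infinity, because $g_{FS}(f')=O(|\zeta|^{-4})$. Hence it vanishes.

*Step 2: areas.* By Ehresmann's theorem there are diffeomorphisms $\Psi_j:X_0\to X_j$ that converge in $C^1$ to the inclusion $X_0\subset\mathcal X$. For a rational curve $f$, put $\gamma_j=\Psi_j\circ f$.

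Identify real tangent vectors with $(1,0)$-vectors, and write $\zeta=t_1+it_2$. Then
$$|\gamma_j^*\omega_{h_j}(\partial_{t_1},\partial_{t_2})|\le C\,h_j(\partial_{t_1}\gamma_j)^{1/2}\,h_j(\partial_{t_2}\gamma_j)^{1/2}.$$
Since $\partial_{t_1}\gamma_j\to f'$, Step 1 shows that the right side tends to zero pointwise. The forms $\gamma_j^*\omega_{h_j}$ are uniformly bounded on $\mathbb P^1$, so their integrals tend to zero.

The forms $\omega_{h_j}$ are closed. We have thus shown that the pairing of the class $[\Psi_j^*\omega_{h_j}]$ with any fixed rational curve tends to zero. By hypothesis, $[\Psi_j^*\omega_{h_j}]\cdot H^{n-1}\to0$. But this number equals $1$ by normalization, a contradiction. ∎

If $n\ge3$, then $H_2(X_0,\mathbb R)=\mathbb R$ by the Lefschetz theorem. In that case a single rational curve gives the hypothesis of Proposition 4.1.

It remains to find, for every $n\ge2$ and every multidegree, one $F_0$ satisfying that hypothesis. Use coordinates $x_0,\dots,x_{c+1},y_1,\dots,y_{n-1}$, and let $P=\{y=0\}\cong\mathbb P^{c+1}$. Take the equations
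$$G_i=\prod_{j=1}^{d_i}l_{ij}(x)+\sum_{a=1}^{n-1}y_a\,g_{ia}(x,y),\qquad 1\le i\le c,$$
where the linear forms $l_{ij}$ are in general position and the forms $g_{ia}$ are general of degree $d_i-1$.

Their zero set $X_0$ is cut out transversally away from $P$, by Bertini's theorem. The intersection $X_0\cap P$ is a reduced union of lines. At each of its points one of two things happens.

- Exactly one $l_{ij}$ vanishes for each $i$. Then the $dG_i$ are independent on $T_P$.
- Two of the $l_{ij}$ vanish for one index $i$, and exactly one for every other index. This occurs at finitely many points. There $dG_i=\sum_a g_{ia}\,dy_a$ is nonzero and vanishes on $T_P$, while the other $c-1$ differentials are independent on $T_P$.

So $X_0$ is cut out transversally everywhere, and $H^{n-1}$ is represented by a sum of lines. This proves the assertions of Theorem 2 about the open set. The last assertion follows from [X], since a nonempty open set meets every nonempty Zariski open set. ∎

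## 5. Complete intersections with large second fundamental form

In this section $V\subset\mathbb P^N$ is a projective manifold of dimension $m=n+c$, with $c\ge3n-1$ and $N\geq m$ arbitrary. Constants are independent of the large integer $k$.

For $x\in\mathbb P^N$, let $\hat x$ be a unit representative. Define the distance $\delta$ by $\cos\delta(x,y)=|\langle\hat x,\hat y\rangle|$. For a tuple $s$ of forms of degree $k$, put $\|s(x)\|=|s(\hat x)|$.

For $p\in V$, choose $e_1,\dots,e_m$ so that $\hat p,e_1,\dots,e_m$ is an orthonormal basis of the tangent space of the affine cone over $V$. By compactness, $V$ has charts $z\mapsto[\psi_p(z)]$ of uniform size, with uniform bounds, of the form
$$\psi_p(z)=\hat p+\sum_i z_ie_i+\nu_p(z).$$
Here $\nu_p$ is holomorphic, is $O(|z|^2)$, and is orthogonal to $\hat p$ and to the $e_i$.

Put $s^p(z)=s(\psi_p(z/\sqrt k))$. Since $|\psi_p(z/\sqrt k)|^k$ is bounded on $B_2$, Cauchy's estimates give
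$$\|s^p\|_{C^3(\bar B_1)}\le C\sup\{\|s(x)\|:x\in V,\ \delta(x,p)\le3/\sqrt k\}.\tag{5.1}$$

Let $\Lambda\subset V$ be a maximal $1/(2\sqrt k)$-separated set. The images of $B_1$ under the rescaled charts centred at the points of $\Lambda$ cover $V$. Comparing volumes gives
$$\#\{q\in\Lambda:\delta(x,q)\le R/\sqrt k\}\le CR^{2m}\qquad(x\in V,\ R\ge1).\tag{5.2}$$

Let $J$ be the vector space of 2-jets $(a,L,Q)$ of holomorphic maps $\mathbb C^m\to\mathbb C^c$, where $a$, $L$, $Q$ are the value, the first derivative and the second derivative. Let $\mathcal B\subset J$ consist of the jets with $a=0$ such that either

- $L$ is not surjective, or
- $Q(v,w)=0$ for some nonzero $v,w\in\ker L$.

The set $\mathcal B$ is closed and algebraic, because $\mathbb P^{m-1}\times\mathbb P^{m-1}$ is complete. Non-surjective $L$ have codimension $n+1$. For surjective $L$, the condition on $Q$ has codimension at least $c-(2n-2)\ge n+1$. Adding the $c$ conditions $a=0$ gives
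$$\operatorname{codim}\mathcal B\ge m+1 .$$

Consequently, within a fixed ball, the $\eta$-neighbourhood of $\mathcal B$ has volume $O(\eta^{2m+2})$. Indeed, Lelong's lower bound for volume shows that a bounded part of a $b$-dimensional algebraic set is covered by $O(\eta^{-2b})$ balls of radius $\eta$.

**Lemma 5.1.** *There are $C_0,\eta>0$ such that, for all large $k$, some $c$-tuple $s$ of forms of degree $k$ satisfies $\|s\|\le C_0$ on $V$ and*
$$\operatorname{dist}\big(j^2s^p(z),\mathcal B\big)\ge\eta\qquad(p\in\Lambda,\ |z|\le1).$$

*Proof.* For $q\in\Lambda$ and multi-indices $|\alpha|\le2$, use the basis chosen at $q$ to define
$$\sigma_{q,\alpha}(x)=k^{|\alpha|/2}\langle x,\hat q\rangle^{k-|\alpha|}\prod_i\langle x,e_i\rangle^{\alpha_i}.$$
Then $\sigma_{q,\alpha}^q(z)=z^\alpha$. Since $\cos\theta\le e^{-\theta^2/2}$ on $[0,\pi/2]$,
$$\|\sigma_{q,\alpha}(x)\|\le Ce^{-k\delta(x,q)^2/8}.$$

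Set $s=\sum_{q,\alpha}w_{q,\alpha}\sigma_{q,\alpha}$ with $w_{q,\alpha}\in\mathbb C^c$. Choose the vectors $w_q=(w_{q,\alpha})_\alpha$ independently and uniformly in the unit ball. By (5.2), $s$ and all its subsums are bounded on $V$ by a constant $C_0$.

Let $R\ge6$ and $\eta=R^{-m-1}$. Let $u_p(z)$ be the part of $s^p(z)$ that comes from the points $q$ with $\delta(p,q)\le R/\sqrt k$. By (5.1) and (5.2),
$$\|u_p\|_{C^3(\bar B_1)}\le C,\qquad \|s^p-u_p\|_{C^2(\bar B_1)}\le Ce^{-R^2/64},\tag{5.3}$$
with $C$ independent of $R$ as well as $k$.

Let $E_p$ be the event that $\operatorname{dist}(j^2u_p(z),\mathcal B)<2\eta$ for some $|z|\le1$. Fix an $\eta$-net of $\bar B_1$ with $O(\eta^{-2m})$ points. If $E_p$ occurs, this distance is at most $C\eta$ at some point $z$ of the net.

Fix such a $z$, and condition on all $w_q$ with $q\ne p$. The map $w_p\mapsto j^2u_p(z)$ is an affine isomorphism onto $J$ whose determinant is a fixed nonzero constant. It sends the unit ball into a fixed ball. Hence
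$$\operatorname{Prob}(E_p)\le C\eta^{-2m}\eta^{2m+2}=CR^{-2m-2}.$$

The event $E_p$ is independent of the family of all $E_{p'}$ with $\delta(p,p')>2R/\sqrt k$. There are at most $CR^{2m}$ other events.

The Lovász local lemma [EL] states the following. If finitely many events each have probability at most $\rho$, each is independent of the family of all but at most $D\geq1$ others, and $4\rho D\le1$, then with positive probability none of them occurs.

Here $\rho D\le CR^{-2}$. Fix $R$ so large that the local lemma applies and the error in (5.3) moves 2-jets by less than $\eta$. Any outcome in which no $E_p$ occurs has the required properties. ∎

**Lemma 5.2.** *Let $M\subset V$ be compact, let $\mu$ be a Hermitian metric near $M$, and let $C_1,\eta>0$. The following holds for all large $k$. Let $s$ be a $c$-tuple of degree $k$, and let $x=[\psi_p(z/\sqrt k)]\in M$, with $|z|\le1$, be a zero of $s$. Suppose that*
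$$|j^2s^p(z)|\le C_1,\qquad\operatorname{dist}(j^2s^p(z),\mathcal B)\ge\eta/2 .$$
*Then $X=V\cap\{s=0\}$ is cut out transversally at $x$, and $\mu|_X$ has negative bisectional curvature at $x$.*

*Proof.* Write the jet as $(0,L,Q)$. It is not in $\mathcal B$, so $L$ is surjective.

Let $v,w\in\ker L$ be unit vectors. The symmetric bilinear form
$$b(\xi,\xi')=\frac{\langle\xi,v\rangle\langle\xi',w\rangle+\langle\xi,w\rangle\langle\xi',v\rangle}{1+|\langle v,w\rangle|^2}$$
has bounded norm and satisfies $b(v,w)=1$. So $(0,L,Q-Q(v,w)\,b)\in\mathcal B$, which gives $|Q(v,w)|\ge\eta/C$.

In the rescaled chart, the metric $k\mu$ is uniformly equivalent to the Euclidean metric. Its Christoffel symbols are $O(k^{-1/2})$ and its curvature is $O(k^{-1})$. Extend $v$ to a holomorphic vector field on $X$, and differentiate the identity $ds^p(v)=0$ along $w$. This gives
$$L\big(\mathrm{II}(w,v)\big)=-Q(v,w)+O(k^{-1/2}).$$
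Since $L$ is bounded, $|\mathrm{II}(w,v)|$ is bounded below by a positive constant independent of $k$. Now (2.1) gives the result. ∎

Taking $V=M=\mathbb P^{n+c}$ and $\mu=g_{FS}$ recovers Mohsen's theorem [Mo] for projective space: for $c\ge3n-1$ and all large $d$, the Fubini–Study metric has negative bisectional curvature on $X_F$ for some $F\in S(n;d,\dots,d)$.

## 6. Proof of Theorem 3

Let $n\ge3$, $c=3n-1$, $m=n+c$ and $N=m+1$. We construct a smooth family of complete intersections $X_t\subset\mathbb P^N$ such that $X_0$ contains a line, while $X_t$ has a Hermitian metric of negative bisectional curvature for all small $t\ne0$. By Theorem 2, these $X_t$ then prove Theorem 3.

**Step 1: a family of hypersurfaces with a contractible line.** Let $\ell=\{x_2=\dots=x_N=0\}$ and $e=2N-2$. Put
$$f_2=x_0^{e-1},\qquad f_j=x_0^{e-2j+2}x_1^{2j-3}\quad(3\le j\le N),\qquad g=x_0^{e-2}x_1^2 .$$
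The monomials $x_0f_j$, $x_1f_j$ and $g$ form a basis of the binary forms of degree $e$.

Let $q$ be a general form of degree $e$ in the square of the ideal of $\ell$. Define
$$V_t=\Big\{\sum_{j=2}^Nx_jf_j+q+tg=0\Big\}.$$
The hypersurface $V_0$ contains $\ell$. It is smooth along $\ell$ because $f_2$ and $f_N$ have no common zero there, and smooth elsewhere by Bertini's theorem. Over a small disc $\Delta$ we obtain a smooth family $\mathcal V\subset\mathbb P^N\times\Delta$.

The normal bundle $\mathcal N$ of $\ell=\ell\times\{0\}$ in $\mathcal V$ is the kernel of
$$(f_2,\dots,f_N,g):\ \mathcal O_\ell(1)^{\oplus(N-1)}\oplus\mathcal O_\ell\longrightarrow\mathcal O_\ell(e).$$
This map is injective on global sections. So $H^0(\mathcal N)=0$, and $\mathcal N$ is a direct sum of negative line bundles.

By Grauert's theorem [G], a compact connected submanifold with negative normal bundle can be contracted to a point of a complex space, by a map that is biholomorphic elsewhere. Embed a neighbourhood of that point in a unit ball. We obtain a neighbourhood $W$ of $\ell$ in $\mathcal V$ and a holomorphic immersion of $W\setminus\ell$ into the ball. By (2.1), the pullback of the complex hyperbolic metric has negative bisectional curvature.

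Choose an open set $W'$ with $\ell\subset W'\Subset W$. Using a partition of unity, choose a Hermitian metric $\mu$ on $\mathcal V\setminus\ell$ that equals this pullback on $W'\setminus\ell$. Let $M=V_0\setminus W'$.

**Step 2: a complete intersection through $\ell$.** Take $s$ from Lemma 5.1 for $V=V_0$, and put
$$s_\ell(x)=s(x_0,x_1,0,\dots,0).$$
Since $\|s\|\le C_0$ on $\ell$, homogeneity gives
$$\|s_\ell(x)\|\le C_0\cos^k\delta(x,\ell).$$
This is exponentially small on a fixed neighbourhood of $M$. By (5.1), for large $k$ the tuple $s'=s-s_\ell$ satisfies the hypotheses of Lemma 5.2 at all its zeros in $M$. Fix such a $k$.

Thus $s'$ vanishes on $\ell$, and $V_0\cap\{s'=0\}$ is transverse and negatively curved at all its points in $M$. By compactness of $M$, the latter property survives small perturbations of $s'$. We may therefore assume that $s'$ is general among the tuples vanishing on $\ell$.

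Then $X_0=V_0\cap\{s'=0\}$ is transverse away from $\ell$, by Bertini's theorem. Along $\ell$, the differentials of the components of $s'$ are $c$ general members of a space of sections generating $\mathcal N^*_{\ell/V_0}(k)$, which has rank $m-1$. They are dependent in codimension $m-c=n>1$, hence nowhere on the curve $\ell$. So $X_0$ is a smooth complete intersection containing $\ell$.

**Step 3: deformation.** For small $t\ne0$, the complete intersection $X_t=V_t\cap\{s'=0\}$ is smooth and lies in $\mathcal V\setminus\ell$. So $\mu$ restricts to a Hermitian metric on it.

On $X_t\cap W'$ this metric has negative bisectional curvature by (2.1). On $X_t\setminus W'$ it has negative bisectional curvature for small $t$, by continuity and the compactness of $X_0\setminus W'$. ∎

## 7. Galois conjugation

**Proof of Theorem 4.** Let $c=3n-1$, let $d$ be large, and let $S=S(n;d,\dots,d)$. We have three nonempty open subsets of $S$:

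- the set $U_1$ where $g_{FS}|_{X_F}$ has negative bisectional curvature (§5);
- the set $U_2$ of Theorem 1;
- the set $U_3$ of Theorem 2.

The field $\mathbb K=\mathbb Q(\zeta_7)$ has three complex embeddings $\sigma_1,\sigma_2,\sigma_3$ that identify $\mathbb K\otimes_{\mathbb Q}\mathbb R$ with $\mathbb C^3$. So $\mathbb K$ is dense in $\mathbb C^3$. Approximating coefficient by coefficient, we find a tuple $F$ over $\mathbb K$ with $\sigma_i(F)\in U_i$ for $i=1,2,3$.

Put $X_i=X_{\sigma_i(F)}$. The bundle $\Omega_{X_1}$ is Griffiths positive, hence ample. Ampleness does not depend on the embedding of $\mathbb K$, so all three cotangent bundles are ample. ∎

**Proof of Corollary 5.** Take the surfaces $X_1,X_2$ of Theorem 4. Extend $\sigma_2\sigma_1^{-1}$ to $\sigma\in\operatorname{Aut}(\mathbb C)$, so that $X_2=X_1^\sigma$.

(a) If $r=1$ or $n=1$, Griffiths positivity is equivalent to ampleness, and so it is invariant. If $r,n\ge2$, consider
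$$E=\big(\Omega_{X_1}\oplus\mathcal O_{X_1}(1)^{\oplus(r-2)}\big)\boxtimes\mathcal O_{\mathbb P^{n-2}}(1)$$
on $X_1\times\mathbb P^{n-2}$. This bundle is Griffiths positive. Its conjugate $E^\sigma$ is not Griffiths semipositive, because semipositivity passes to restrictions and quotients, and would therefore pass to $\Omega_{X_2}$.

(b) Recall that $E$ is dual Nakano positive if $E^*$ is Nakano negative. For a Kähler metric, the Nakano form $\sum R_{i\bar jk\bar l}\tau^{ik}\overline{\tau^{jl}}$ depends only on the symmetric part of $\tau$. In dimension two, every symmetric tensor is the symmetric part of some $v\otimes w$. Hence $T_{X_1}$ is Nakano seminegative.

For each $q\ge1$, the Bloch–Gieseker construction [L, Theorem 4.1.10] gives a finite surjection $\rho:Z\to X_1$ from a smooth projective surface and a line bundle $L$ with $L^q=\rho^*\mathcal O(1)$. The bundle $L$ is ample, so
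$$E_q=\rho^*\Omega_{X_1}\otimes L$$
is dual Nakano positive.

Suppose that $E_q^\sigma$ were Griffiths semipositive for every $q$. Tensor the dual metric with the $q$-th root of the Fubini–Study metric on $L^\sigma$, and sum over the fibres of $\rho^\sigma$ with multiplicities. This gives a continuous Hermitian metric $h_q$ on $T_{X_2}$.

For each local weight $\varphi$ of the Fubini–Study metric on $\mathcal O(1)$, the function $e^{\varphi/q}h_q$ is plurisubharmonic off the branch locus. Being continuous, it is plurisubharmonic everywhere. Normalize $h_q$ as in (2.2) and let $q\to\infty$. Since $e^{\varphi/q}\to1$ locally uniformly, Lemma 2.1 and the proof of Proposition 2.2 give a nonzero psh form on $X_2$. This contradicts Theorem 4. ∎
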